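\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Normal numbers with bounded partial quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  H. L. Montgomery asked whether a normal number can have bounded partial
  quotients.  Metric arguments show that it can, but they do not exhibit an
  example.  In this note we construct such a number~$x$.  All its partial
  quotients are $1$ or~$2$, they are computed in polynomial time, and for
  every integer base~$b$ the discrepancy of $(b^nx \bmod 1)_{0\le n<N}$ is
  $O((\log N)^4\log\log N/N)$.  The metric arguments give only the order
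  $\sqrt{\log\log N/N}$.  We obtain the same bound for a computable number
  with Lagrange constant~$3$, the least possible value for an irrational
  number that is not quadratic.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Given an integer base $b\ge2$, a real number~$x$ and a finite set~$J$ of
non-negative integers, let
\begin{displaymath}
  \Delta_b(J,x)=\sup_A\Bigl|\,\#\bigl\{n\in J:\{b^nx\}\in A\bigr\}
  -|A|\,\#J\,\Bigr|,
\end{displaymath}
where $A$ ranges over the subintervals of $[0,1)$ and $\{y\}$ is the
fractional part of~$y$.  The discrepancy of~$x$ in base~$b$ is
$D_N(b,x)=\Delta_b(\{0,\ldots,N-1\},x)/N$.  The number~$x$ is \emph{normal
to base~$b$} if $D_N(b,x)$ tends to~$0$, and \emph{absolutely normal} if
this happens for every~$b$.  By a theorem of Schmidt~\cite{Schmidt},
$D_N(b,x)$ is never $o((\log N)/N)$.  For one given base, Levin~\cite{Levin}
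constructed a number with discrepancy $O((\log N)^2/N)$.  For all bases at
once, Aistleitner, Becher, Scheerer and Slaman~\cite{ABSS} obtained
$O(N^{-1/2})$.

Montgomery~\cite{Montgomery} asked whether there is a normal number whose
continued fraction $[0;a_1,a_2,\ldots]$ has bounded partial quotients.
R.~C.~Baker observed that there is one, because Kaufman~\cite{Kaufman} had
found a measure with polynomial Fourier decay on a set of such continued
fractions.  Queff\'elec and Ramar\'e~\cite{QR} extended this to the partial
quotients $1$ and~$2$, and Hochman and Shmerkin~\cite{HS} proved existence
for any two values.  These results concern almost every point of a measure.
For a measure with polynomial Fourier decay, the discrepancy of almost every
point is $O(\sqrt{\log\log N/N})$ and this order is exact~\cite{TZ}.  We
know of no smaller bound for a number with bounded partial quotients, even
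in a single base.

The problem of exhibiting an example is recorded in Queff\'elec's
survey~\cite[Section~4]{Queffelec} and, as far as we know, it has remained
open.  Korobov's normal numbers with explicit continued fractions have
unbounded partial quotients, see~\cite{Queffelec}, and so does the number of
Becher and Yuhjtman~\cite{BY}.  We give an example in the sense that is
usual for absolutely normal numbers~\cite{BHS,BY}, namely by a polynomial
time algorithm rather than a closed formula.  Its discrepancy is optimal up
to a power of $\log N$.

\begin{theorem}\label{thm:1}
  Let $a$ and $a'$ be distinct positive integers.  There is a number~$x$
  with all its partial quotients in $\{a,a'\}$ such that, for every integer
  $b\ge2$,
  \begin{equation}\label{eq:main}
    D_N(b,x)=O\bigl((\log N)^4\log\log N/N\bigr),
  \end{equation}
  and whose first $n$ partial quotients are computed by a deterministic
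  algorithm in time polynomial in~$n$.
\end{theorem}

Our second result concerns how badly approximable a normal number can be.
The \emph{Lagrange constant} of an irrational~$x$ is
$\limsup_{q\to\infty}1/(q\min_p|qx-p|)$.  It is finite exactly when the
partial quotients are bounded.  By Markov's theorem, see~\cite{CF}, every
number with Lagrange constant less than~$3$ is quadratic.  So the value~$3$
below cannot be lowered without proving that some quadratic irrational is
normal.

\begin{theorem}\label{thm:2}
  There is a computable number~$x$ with Lagrange constant~$3$ that
  satisfies~\eqref{eq:main} for every integer $b\ge2$.
\end{theorem}

Both continued fractions are built by extending finite words.  For a word
$w=a_1\cdots a_n$ of positive integers let $g_w(y)=[0;a_1,\ldots,a_n+y]$,
let $I_w=g_w([0,1])$, and let $Q(w)$ be the square of the denominator of
$g_w(0)$.  For the empty word $g_w$ is the identity and $Q(w)=1$.  To each
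integer $m\ge1$ we attach
\begin{displaymath}
  M=2^m,\qquad B=4+\lfloor(\log_2m)^{1/9}\rfloor,
\end{displaymath}
and the largest integer~$r$ such that $r^{r!}\le B$.  Both $B$ and~$r$ tend
to infinity with~$m$.  A word~$w'$ with prefix~$w$ is a \emph{uniform
extension of~$w$ of order~$m$} if $2^MQ(w)\le Q(w')\le2^{2M}Q(w)$ and
\begin{displaymath}
  \Delta_b(J,x)\le61B^9m^4
\end{displaymath}
for every $x\in I_{w'}$, every base $b\le r$, and every set~$J$ of
consecutive integers~$n$ satisfying $Q(w)\le b^n<Q(w')$.

Given two distinct words $u_0,u_1$ of the same even length, we define in
Section~\ref{sec:greedy} the \emph{greedy extension} of~$w$ of order~$m$.
It consists of~$wu_0$ followed by copies of $u_0$ and~$u_1$.
Proposition~\ref{pro:uniform} states that it is uniform as soon as $m$
exceeds a bound that depends only on $u_0$ and~$u_1$.
Proposition~\ref{pro:time} states that it can be computed quickly.

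The greedy choice controls Spencer's hyperbolic cosine
potential~\cite{Spencer}.  The use of this potential with sparse,
uncorrelated coordinates of Haar type is due to Bansal, Jiang, Singla and
Sinha~\cite{BJSS}, who assign signs to independent random points.  In our
setting each choice moves all later points of all the orbits, and a Fourier
decay theorem of Li~\cite{Li} takes the place of independence.  The
concatenation of pieces of order $m=2^d$, each well distributed along all
its segments, is the scheme of Levin~\cite{Levin} and of Becher and
Carton~\cite{BC}.

We now deduce the theorems from the two propositions.  For
Theorem~\ref{thm:1} take $u_0=aa$ and $u_1=a'a'$.  Let $v_0$ be the empty
word, let $v_{d+1}$ be the greedy extension of~$v_d$ of order~$2^d$, and let
$x$ be the point common to all the intervals~$I_{v_d}$.  Fix a base~$b$.
The sets $J_d=\{n:Q(v_d)\le b^n<Q(v_{d+1})\}$ partition the non-negative
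integers.  For all large~$d$, every segment~$J$ of~$J_d$ satisfies
$\Delta_b(J,x)=O(d\,16^d)$.  Since $\Delta_b$ is subadditive on disjoint
sets, $ND_N(b,x)=O(d\,16^d)$ when $N-1\in J_d$.  In that case, with $m=2^d$,
we have $N\log_2b>\log_2Q(v_d)\ge2^{m/2}$.  Hence $2^d=O(\log N)$,
and~\eqref{eq:main} follows.  The length of~$v_d$ is also at least a
constant times~$2^{m/2}$.  So $v_{d+1}$ is needed for the first $n$ partial
quotients only if $2^m=O(n^2)$, and Proposition~\ref{pro:time} gives the
time bound.

For Theorem~\ref{thm:2} consider the pairs of words $u_0=22\,1^{2k}$ and
$u_1=1^{2k+2}$, where exponents denote repetition.  At stage~$d$ compute the
greedy extension of~$v_d$ of order~$2^d$ for each $k=1,\ldots,d+1$.  Let
$v_{d+1}$ be the uniform one with the largest~$k$, or the one with $k=1$ if
none is uniform.  Uniformity is decidable: it involves finitely many
functions $\{b^nx\}$, all piecewise affine with rational coefficients, so it
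is a first order sentence about the ordered field of real numbers.  By
Proposition~\ref{pro:uniform}, the chosen extension is uniform for all
large~$d$ and the chosen~$k$ tends to infinity.  The
estimate~\eqref{eq:main} follows as before.  The partial quotient~$2$ occurs
infinitely often, in pairs separated by runs of $1$s whose lengths tend to
infinity.  The Lagrange constant is the upper limit of
$[a_n;a_{n+1},\ldots]+[0;a_{n-1},\ldots,a_1]$, see~\cite{CF}.  This sum is
at most~$3$ when $a_n=1$, and along the indices with $a_n=2$ it tends to
$[2;2,1,1,\ldots]+[0;1,1,\ldots]=3$.

\section{Greedy extensions}\label{sec:greedy}

We write $e_\xi(y)=\exp(2\pi i\xi y)$.  The \emph{frequencies} of a
$1$-periodic function~$f$ are the integers at which its Fourier coefficients
are non-zero.  We write $\|f\|$ for the sum of the moduli of these
coefficients, $\int f$ for the integral over a period, and $\nu(f)$ for the
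integral of~$f$ against a measure~$\nu$.

Fix two distinct words $u_0,u_1$ of the same even length.  The usual
recurrences for convergents give, for every word~$v$,
\begin{equation}\label{eq:cf}
  g_v(y)=g_v(0)\pm\frac1{Q(v)}\,\frac{y}{1+\rho y}
  \qquad\text{and}\qquad
  4Q(v)\le Q(vu_j)\le\Gamma Q(v),
\end{equation}
where $\rho\in[0,1]$ depends on~$v$ and $\Gamma$ depends only on $u_0,u_1$.
In particular $|I_v|\le1/Q(v)$.  Let $\mu$ be the law of the number whose
sequence of partial quotients is $u_{j_1}u_{j_2}\cdots$, for independent
fair bits $j_1,j_2,\ldots$.  Its image~$\mu_v$ under~$g_v$ is supported
on~$I_v$, and
\begin{equation}\label{eq:split}
  \mu_v=\tfrac12(\mu_{vu_0}+\mu_{vu_1}).
\end{equation}

The first lemma states that these measures have Fourier decay, uniformly
in~$v$.

\begin{lemma}\label{lem:decay}
  There is an integer~$K$, depending only on $u_0$ and~$u_1$, such that
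  $|\mu_v(e_\xi)|\le2^{-s}$ for every word~$v$, every $s\ge1$ and every
  $\xi$ with $|\xi|\ge2^{Ks}Q(v)$.
\end{lemma}
\begin{proof}
  We use the following theorem of Li~\cite[Theorem~1.5]{Li}, which extends
  work of Bourgain and Dyatlov~\cite{BD}.  Consider a finitely supported
  probability measure on $\mathrm{SL}_2(\mathbb R)$ whose support generates
  a Zariski dense subgroup, and let $\nu$ be its stationary measure on the
  projective line.  There are $\epsilon_0,\epsilon_1>0$ such that
  $|\nu(e^{i\zeta\varphi}\chi)|\le\zeta^{-\epsilon_1}$ for all large~$\zeta$
  and all real functions $\varphi,\chi$ satisfying $|\chi|\le1$,
  $\|\varphi\|_{C^2}+\mathrm{Lip}(\chi)\le\zeta^{\epsilon_0}$, and
  $|\varphi'|\ge\zeta^{-\epsilon_0}$ on the support of~$\chi$.

  Since $u_0$ and $u_1$ have even length, $g_{u_0}$ and $g_{u_1}$ are given
  by hyperbolic matrices of determinant~$1$.  Their attracting fixed points
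  are distinct quadratic irrationals in $(0,1)$.  Their repelling fixed
  points are the conjugates of these, which are negative and distinct.  So
  the two matrices have no common fixed point, and the group they generate
  contains a non-abelian free group.  It is Zariski dense, because proper
  algebraic subgroups of $\mathrm{SL}_2$ are virtually solvable.
  By~\eqref{eq:split}, $\mu$ is stationary for the uniform measure on the
  two matrices.

  On $[-1/2,2]$ the functions $y/(1+\rho y)$, for $0\le\rho\le1$, are
  uniformly bounded in~$C^2$ and their derivatives are uniformly bounded
  below.  Extend them to the projective line with uniformly bounded $C^2$
  norms, and fix $\chi$ supported in $[-1/2,2]$ and equal to~$1$ on $[0,1]$.
  By~\eqref{eq:cf} and Li's theorem,
  $|\mu_v(e_\xi)|\le(|\xi|/Q(v))^{-\epsilon_1}$ whenever $|\xi|/Q(v)$
  exceeds a constant.  The lemma follows.
\end{proof}

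We now fix the order~$m$ and introduce the functions whose sums will be kept
small.  Let $H=M^{10}$ and
\begin{displaymath}
  \cB=\{c^{r!}: 2\le c\le r,\ c\text{ is not a perfect power}\}.
\end{displaymath}
The elements of~$\cB$ are at most~$B$ and they are pairwise multiplicatively
independent.  We call \emph{Haar functions} the following $M^2$ functions on
$[0,1)$: the constant~$1$ and, for each dyadic interval of length greater
than~$M^{-2}$, the function equal to~$1$ on its left half, to~$-1$ on its
right half and to~$0$ elsewhere.

For $b\in\cB$ let $\cI_b$ be the set of triples $i=(b,c,h)$ where $1\le c<b$
and $h$ is a Haar function.  Let $\cI$ be the union of the sets~$\cI_b$.
Writing $d(y)=\lfloor b\{y\}\rfloor$ for the first digit of~$y$, define
\begin{displaymath}
  f_i(y)=\Bigl(\one_{d(y)=c}-\frac1b\Bigr)h(\{by\}),\qquad
  f_i^*(y)=\bigl(\one_{d(y)=c}-\one_{d(y)=0}\bigr)h(\{by\}),
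\end{displaymath}
and $p_i=b^{-1}\int h^2$.  For instance, if $b=2$ and $h$ belongs to the
dyadic interval with binary word~$z$, then a sum of values $f_i^*(2^nx)$
counts the occurrences of $1z0$ and $0z1$ in~$x$, minus those of $0z0$
and~$1z1$.  Note that
\begin{equation}\label{eq:count}
  \#\cI\le B^2M^2\qquad\text{and}\qquad\sum_{i\in\cI}p_i\le B(2m+1).
\end{equation}
Let $\psi_i$ and $\psi_i^*$ be the convolutions of $f_i$ and~$f_i^*$ with
the Fej\'er kernel whose $k$-th Fourier coefficient is $\max(0,1-|k|/H)$.
The next lemma says that these two families are sparse and almost
biorthogonal.

\begin{lemma}\label{lem:tests}
  Let $m$ be large, $b\in\cB$ and $i\in\cI_b$.  Every frequency~$k$ of
  $\psi_i$ or~$\psi_i^*$ satisfies $|k|<H$ and $b\nmid k$.  Moreover,
  \begin{displaymath}
    |\psi_i|\le1,\qquad
    \sum_{j\in\cI_b}|\psi_j^*|\le2Bm,\qquad
    \int\psi_i^2\le p_i,\qquad
    \sum_{j\in\cI_b}\Bigl|\int\psi_i\psi_j^*-\one_{i=j}\,p_i\Bigr|
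    \le\frac{p_i}2.
  \end{displaymath}
\end{lemma}
\begin{proof}
  The translates of~$f_i$ by $0,1/b,\ldots,(b-1)/b$ add up to zero, and the
  same holds for~$f_i^*$.  This gives the claim on frequencies.  We have
  $|f_i|\le1$, $\int f_i^2\le p_i$ and
  $\sum_j|f_j^*|\le(b-1)(2m+1)\le2Bm$.  Convolution with a probability
  density preserves these three bounds.

  Under Lebesgue measure $d(y)$ and $\{by\}$ are independent and uniform, so
  $\int f_if_j^*=\one_{i=j}\,p_i$.  Each of $f_i$ and $f_j^*$ has variation
  at most~$6b$ over a period, hence its $k$-th Fourier coefficient has
  modulus at most $b/|k|$.  By Parseval's identity,
  \begin{displaymath}
    \Bigl|\int\psi_i\psi_j^*-\int f_if_j^*\Bigr|
    \le\sum_{k\ne0}\frac{b^2}{k^2}\Bigl(\frac{2|k|}H\Bigr)^{1/2}
    \le8b^2M^{-5}.
  \end{displaymath}
  There are fewer than $bM^2$ indices~$j$, and $p_i\ge M^{-2}/b$.  The last
  inequality follows as soon as $M\ge16B^4$.
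\end{proof}

We shall act on one base at a time.  The next lemma provides a position at
which this does not interfere with the other bases.

\begin{lemma}\label{lem:position}
  Let $b\in\cB$ and $T\ge1$.  There is an integer~$n$ with
  $2^{50B^3m}T\le b^n\le2^{91B^3m}T$ such that $|kb^n-k'c^{n'}|\ge T$ for
  all $c\in\cB\setminus\{b\}$, all $n'\ge0$ and all integers $k,k'$ with
  $0<|k|,|k'|<H$.
\end{lemma}
\begin{proof}
  Let $R=2^{50B^3m}$ and let $n_0$ be the least integer with
  $b^{n_0}\ge RT$.  The $B$ candidates $n=n_0+40Bmj$, for $0\le j<B$, lie in
  the required range.  As $\#\cB<B$, it is enough to show that each~$c$
  rules out at most one of them.

  Suppose that $c$ rules out $n_1<n_2$.  Then there are two numbers
  $k_j'c^{n_j'}/(k_jb^{n_j})$, for $j=1,2$, at distance less than $1/R$
  from~$1$.  Their quotient
  \begin{displaymath}
    \theta=\frac{k_2'k_1}{k_2k_1'}\cdot\frac{c^{\ell'}}{b^{\ell}},
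    \qquad\text{where }\ell=n_2-n_1\text{ and }\ell'=n_2'-n_1',
  \end{displaymath}
  satisfies $|\theta-1|<3/R$.  Since $b^\ell>2H^2$, we have $\ell'\ge0$.  So
  $\theta$ is a rational with denominator at most
  $H^2b^\ell\le2^{20m+40B^3m}<R/3$, and therefore $\theta=1$.  It follows
  that $|\ell'v_p(c)-\ell v_p(b)|\le20m$ for every prime~$p$, where $v_p$ is
  the $p$-adic valuation.  By multiplicative independence there are primes
  $p,q$ with $v_p(b)v_q(c)\ne v_q(b)v_p(c)$.  Eliminating~$\ell'$ gives
  $\ell\le20m(v_p(c)+v_q(c))<40Bm$, which contradicts the spacing of the
  candidates.
\end{proof}

We can now define the greedy extension of a word~$w$.  Set
\begin{gather*}
  \varepsilon=M^{-40},\qquad Z=M^B,\qquad L=B^4m,\qquad
  \lambda=B^{-7}m^{-2},\\
  \tau=\lceil M/L\rceil,\qquad T_t=2^{tL}Q(w).
\end{gather*}
For $i\in\cI_b$ and $t\ge1$ let
\begin{displaymath}
  X_{i,t}(x)=\sum_{n\,:\,T_t\le b^n<T_{t+1}}\psi_i(b^nx)
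  \qquad\text{and}\qquad
  S_{i,t}=X_{i,1}+\cdots+X_{i,t},
\end{displaymath}
and let $X_{i,t}=S_{i,t}=0$ for $t\le0$.  The sum~$X_{i,t}$ has at most $L$
terms.

Let $w_1$ be obtained by appending copies of~$u_0$ to~$w$ until $Q$ exceeds
$T_1/Z^2$.  At least one copy is appended.  Let $Y_0=0$.  For
$t=1,\ldots,\tau$ the word~$w_{t+1}$ is obtained from~$w_t$ in four steps.
\begin{enumerate}[(i)]
\item For each $i\in\cI$ take a multiple $\sigma_{i,t}$ of~$\varepsilon$
  within~$\varepsilon$ of $S_{i,t-2}(g_{w_t}(0))$.  Let
  $\alpha_{i,t}=\sinh(\lambda\sigma_{i,t})$,
  $\gamma_{i,t}=\cosh(\lambda\sigma_{i,t})$ and
  \begin{displaymath}
    Y_t=\sum_{i\in\cI}\bigl(\lambda\alpha_{i,t}X_{i,t}
    +6\lambda^2\gamma_{i,t}X_{i,t}^2\bigr).
  \end{displaymath}
\item Take $b\in\cB$ such that
  $\sum_{i\in\cI_b}|\alpha_{i,t}|p_i\ge B^{-1}\sum_{i\in\cI}|\alpha_{i,t}|p_i$.
  Let $n$ be the least integer given by Lemma~\ref{lem:position} for $b$
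  and~$T_t$, and let
  \begin{displaymath}
    \phi_t(x)=\frac1{4Bm}\sum_{j\in\cI_b}\sgn(\alpha_{j,t})\,\psi_j^*(b^nx).
  \end{displaymath}
\item Take an integer~$\beta_t$ within~$1$ of $\mu_{w_t}(Y_{t-1})$, with
  $\beta_1=0$, and let
  \begin{displaymath}
    W_t=(1-\phi_t)(Y_{t-1}+Y_t-\beta_t).
  \end{displaymath}
\item Start with $v=w_t$.  While $Q(v)\le T_{t+1}/Z^2$, evaluate
  $\mu_{vu_0}(W_t)$ and $\mu_{vu_1}(W_t)$ with error at most $1/M$, and
  replace~$v$ by the word~$vu_j$ with the smaller result, taking $j=0$ in
  case of a tie.  The final~$v$ is~$w_{t+1}$.
\end{enumerate}
The word $w_{\tau+1}$ is the \emph{greedy extension of~$w$ of order~$m$}.
The results of Section~\ref{sec:uniform} hold however the roundings and the
base are chosen.  A definite way of choosing them is given in
Section~\ref{sec:time}.

\section{Greedy extensions are uniform extensions}\label{sec:uniform}

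In this section $m$, and with it~$B$, is large in terms of $u_0$ and~$u_1$.
No condition on~$m$ depends on~$w$, and the constants implied by~$O$ are
absolute.  The first lemma shows that the functions~$\psi_i$ control the
discrepancy.  It uses Gordin's decomposition~\cite{Gordin} of a function
into a martingale difference and a coboundary.

\begin{lemma}\label{lem:reduction}
  Let $b\in\cB$, let $x$ be real and let $J$ be a set of at most $2M$
  consecutive non-negative integers.  If
  $|\sum_{n\in J}\psi_i(b^nx)|\le S$ for every $i\in\cI_b$, then
  $\Delta_b(J,x)\le8bmS+O(1)$.
\end{lemma}
\begin{proof}
  On the circle, the indicator of an interval~$A$ lies between two piecewise
  linear functions with Lipschitz constant at most~$M$, variation at
  most~$2$, and integral within $1/M$ of~$|A|$.  So it is enough to prove
  $|\sum_{n\in J}g(b^nx)|\le8bmS+O(1)$ for every periodic~$g$ with mean
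  zero, Lipschitz constant at most~$M$ and variation at most~$2$.

  Let $Pg(y)=b^{-1}\sum_{c=0}^{b-1}g((y+c)/b)$.  The operator~$P$ preserves
  the mean, and it divides Lipschitz constants and variations by at
  least~$b$.  Hence $G=\sum_{j\ge0}P^jg$ has mean zero, Lipschitz constant
  at most~$2M$ and variation at most~$4$, and $g=G-PG$.  Let
  $F(y)=G(y)-PG(by)$.  Then $g(y)-F(y)=PG(by)-PG(y)$, so the sums of $g$ and
  of~$F$ over the points $b^nx$, $n\in J$, differ by~$O(1)$.

  For $0\le y<1$ put $G_c(y)=G((c+y)/b)-G(y/b)$.  Then
  \begin{displaymath}
    F(y)=\sum_{c=1}^{b-1}\Bigl(\one_{d(y)=c}-\frac1b\Bigr)G_c(\{by\}).
  \end{displaymath}
  Each $G_c$ is bounded by~$4$, has variation at most~$4$ and has Lipschitz
  constant at most~$2M$.  Its projection on the span of the Haar functions
  is its average over dyadic intervals of length~$M^{-2}$, which is within
  $2/M$ of~$G_c$.  In this projection the coefficient attached to a dyadic
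  interval is at most half the variation of~$G_c$ on that interval.  So the
  moduli of the coefficients add up to at most $4+4m$.  We obtain
  \begin{displaymath}
    F=\sum_{i\in\cI_b}\kappa_if_i+O(1/M)
    \qquad\text{with}\qquad\sum_{i\in\cI_b}|\kappa_i|\le8bm.
  \end{displaymath}
  Convolve both sides with the Fej\'er kernel.  As $F$ has Lipschitz
  constant at most~$4M$, it changes by $O(M(\log H)/H)$.  Therefore
  $F=\sum_i\kappa_i\psi_i+O(1/M)$ uniformly, and summing over~$J$ ends the
  proof.
\end{proof}

We record two facts about the words~$w_t$.  By~\eqref{eq:cf} and the
stopping rule, and since $\Gamma\le Z$,
\begin{equation}\label{eq:scale}
  T_t/Z^2<Q(w_t)\le T_t/Z.
\end{equation}
Let $f$ be a real trigonometric polynomial.
\begin{enumerate}[(A)]
\item If all non-zero frequencies of~$f$ have modulus at least~$T_t$, then
  $|\mu_{w_t}(f)-\int f|\le\varepsilon\|f\|$.
\item If $|f|\le M^3$ and all frequencies of~$f$ have modulus at most
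  $2^{92B^3m}T_t$, then $f$ varies by at most~$\varepsilon$
  on~$I_{w_{t+1}}$.
\end{enumerate}
Fact~(A) follows from Lemma~\ref{lem:decay}, because $B\ge40K$.  Fact~(B)
follows from Bernstein's inequality, which bounds the variation by
$2\pi M^32^{92B^3m}Z^22^{-L}$.  In particular,
\begin{equation}\label{eq:sigma}
  |S_{i,t-2}(x)-\sigma_{i,t}|\le2\varepsilon
  \qquad\text{for all }x\in I_{w_t}.
\end{equation}

The quantities to be bounded are
\begin{displaymath}
  \Psi_t(x)=\sum_{i\in\cI}\cosh(\lambda S_{i,t}(x))
  \qquad\text{and}\qquad C_t=\sum_{i\in\cI}\gamma_{i,t}.
\end{displaymath}
The next lemma shows that the polynomials~$Y_t$ account for the growth
of~$\Psi_t$.

\begin{lemma}\label{lem:potential}
  For $1\le t\le\tau$ and $x\in I_{w_t}$,
  $\Psi_t(x)\le\#\cI+\sum_{s=1}^t(Y_s(x)+\varepsilon C_s)$.
\end{lemma}
\begin{proof}
  Fix $i$ and~$x$ and drop them from the notation.  For $1\le s\le t$, the
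  mean value theorem gives
  $\cosh(\lambda S_s)-\cosh(\lambda S_{s-1})=\lambda X_s\sinh(\lambda\theta)$
  for some~$\theta$ between $S_{s-1}$ and~$S_s$.  By~\eqref{eq:sigma},
  $|\theta-\sigma_s|\le|X_{s-1}|+|X_s|+2\varepsilon$.  This is at most~$3L$,
  and $\lambda L=1/(B^3m)$ is small.  Hence
  $|\sinh(\lambda\theta)-\alpha_s|\le2\gamma_s\lambda|\theta-\sigma_s|$, and
  \begin{displaymath}
    \cosh(\lambda S_s)-\cosh(\lambda S_{s-1})
    \le\lambda\alpha_sX_s
    +\lambda^2\gamma_s\bigl(X_{s-1}^2+4X_s^2+4\varepsilon^2\bigr).
  \end{displaymath}
  We have $X_0=0$.  For $s\ge2$ we have
  $|\sigma_s-\sigma_{s-1}|\le L+4\varepsilon$, so
  $\gamma_s\le2\gamma_{s-1}$.  Summing over $s$ and~$i$ gives the claim.
\end{proof}

The main step is that the terms $Y_t(x)$ are bounded by a telescoping sum.
The factor $1-\phi_t$ makes the mean of the linear part of~$Y_t$ negative,
and this pays for the quadratic part.  We let $\beta_{\tau+1}$ be an integer
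within~$1$ of $\mu_{w_{\tau+1}}(Y_\tau)$.

\begin{lemma}\label{lem:step}
  Let $1\le t\le\tau$ and suppose that $C_s\le M^3$ for $1\le s\le t$.  Then
  $\|Y_{t-1}\|$ and $\|W_t\|$ are at most $M^{34}$,
  $|\beta_{t+1}|\le M^3/m+1$, and
  \begin{displaymath}
    Y_{t-1}(x)\le\beta_t-\beta_{t+1}+10
    \qquad\text{for all }x\in I_{w_{t+1}}.
  \end{displaymath}
\end{lemma}
\begin{proof}
  By Lemma~\ref{lem:tests}, $|X_{i,s}|\le L$, $\|X_{i,s}\|\le2HL$,
  $|\phi_t|\le1/2$ and $\|\phi_t\|\le H$.  Since
  $|\alpha_{i,s}|\le\gamma_{i,s}$, we get for $1\le s\le t$
  \begin{displaymath}
    |Y_s|\le M^3/m\qquad\text{and}\qquad
    \sum_{i\in\cI}\bigl(\lambda|\alpha_{i,s}|\,\|X_{i,s}\|
    +6\lambda^2\gamma_{i,s}\|X_{i,s}\|^2\bigr)\le M^{23}.
  \end{displaymath}
  This gives the bounds on $\|Y_{t-1}\|$, $\|W_t\|$ and~$\beta_{t+1}$.  It
  also shows that the errors caused by the uses of~(A) below add up to
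  $O(\varepsilon M^{34})=O(M^{-6})$.

  We claim that $\mu_{w_t}(W_t)\le2$.  Let $b$ and~$n$ be as in step~(ii).
  Dropping the index~$t$ from $\phi$, $\alpha$, $\gamma$ and~$X$, write
  \begin{displaymath}
    W_t=(1-\phi)(Y_{t-1}-\beta_t)
    +\lambda\sum_{i\in\cI}\alpha_i(1-\phi)X_i
    +6\lambda^2\sum_{i\in\cI}\gamma_i(1-\phi)X_i^2.
  \end{displaymath}
  We bound the integrals of the three terms against~$\mu_{w_t}$, up to the
  errors just mentioned.

  The frequencies of~$Y_{t-1}$ have modulus less than $2HT_t$, and those
  of~$\phi$ have modulus at least $b^n\ge2^{50B^3m}T_t$.  So (A) applies to
  $\phi\,(Y_{t-1}-\beta_t)$, which has no constant term.  By the choice
  of~$\beta_t$, the first term contributes at most~$1$.

  For the second term, (A) applies to each~$X_i$, and $\int X_i=0$.  If
  $i\notin\cI_b$, then by Lemma~\ref{lem:position} all frequencies
  of~$\phi X_i$ have modulus at least~$T_t$.  So (A) applies and
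  $\int\phi X_i=0$.  If $i\in\cI_b$, all frequencies of~$\phi X_i$ are
  multiples of a power of~$b$ that is at least~$T_t$, so (A) applies again.
  No frequency of $\psi_i$ or~$\psi_j^*$ is divisible by~$b$, hence
  $\psi_i(b^{n'}x)$ is orthogonal to~$\phi$ unless $n'=n$.  The term $n'=n$
  is present in~$X_i$ because $B>91$.  By Lemma~\ref{lem:tests},
  \begin{displaymath}
    \alpha_i\int\phi X_i
    =\frac{\alpha_i}{4Bm}\sum_{j\in\cI_b}\sgn(\alpha_j)\int\psi_i\psi_j^*
    \ge\frac{|\alpha_i|p_i}{8Bm}.
  \end{displaymath}
  By the choice of~$b$, the second term contributes at most
  $-\lambda(8B^2m)^{-1}\sum_{i\in\cI}|\alpha_i|p_i$.

  For the third term we use $1-\phi\le3/2$.  All frequencies of~$X_i^2$ are
  multiples of an integer that is at least~$T_t$, so (A) applies.  The
  summands of~$X_i$ are pairwise orthogonal, so $\int X_i^2\le Lp_i$.  The
  third term thus contributes at most $9\lambda^2L\sum_i\gamma_ip_i$.

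  Since $\gamma_i\le|\alpha_i|+1$ and $\lambda L=1/(B^3m)$, we arrive at
  \begin{displaymath}
    \mu_{w_t}(W_t)\le1
    +\frac{\lambda}{B^2m}\Bigl(\frac9B-\frac18\Bigr)
     \sum_{i\in\cI}|\alpha_i|p_i
    +\frac{9\lambda}{B^3m}\sum_{i\in\cI}p_i+O(M^{-6}).
  \end{displaymath}
  The claim follows from $B\ge72$ and~\eqref{eq:count}.

  By \eqref{eq:cf} and~\eqref{eq:scale}, step~(iv) appends at most $L$
  words.  By~\eqref{eq:split}, each of them increases $\mu_v(W_t)$ by at
  most $2/M$.  So $\mu_{w_{t+1}}(W_t)\le3$.  Let $V=Y_{t-1}+Y_t-\beta_t$,
  which satisfies $|V|\le M^3$, and let $x\in I_{w_{t+1}}$.  By~(B), both
  $\phi$ and $Y_{t-1}$ vary by at most~$\varepsilon$ on~$I_{w_{t+1}}$.  Hence
  $(1-\phi(x))\,\mu_{w_{t+1}}(V)\le4$, and so $\mu_{w_{t+1}}(V)\le8$.
  Finally, $\mu_{w_{t+1}}(V)\ge(Y_{t-1}(x)-1)+(\beta_{t+1}-1)-\beta_t$.
\end{proof}

The three lemmas combine into the statement that gives this section its
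title.

\begin{proposition}\label{pro:uniform}
  There is an integer~$m_0$, depending only on $u_0$ and~$u_1$, such that
  for every word~$w$ and every $m\ge m_0$ the greedy extension of~$w$ of
  order~$m$ is a uniform extension of~$w$ of order~$m$.
\end{proposition}
\begin{proof}
  Let $w'=w_{\tau+1}$.  By~\eqref{eq:scale},
  $T_\tau\le Q(w')\le T_{\tau+1}$, so $2^MQ(w)\le Q(w')\le2^{2M}Q(w)$.

  We show by induction that, for $1\le t\le\tau$, we have $C_t\le M^3$ and
  $\Psi_{t-1}\le M^3/2$ on~$I_{w_{t+1}}$.  First, $C_1\le2\#\cI\le M^3$.
  Suppose that $C_s\le M^3$ for $s\le t$, and let $x\in I_{w_{t+1}}$.  Adding
  the inequalities of Lemma~\ref{lem:step} for $1,\ldots,t$ gives
  $\sum_{s<t}Y_s(x)\le10t+M^3/m+1$.  By Lemma~\ref{lem:potential}
  and~\eqref{eq:count},
  \begin{displaymath}
    \Psi_{t-1}(x)\le B^2M^2+10t+M^3/m+2\le M^3/2.
  \end{displaymath}
  If $t<\tau$, then \eqref{eq:sigma} gives
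  $C_{t+1}\le2\Psi_{t-1}(x)\le M^3$, and the induction continues.

  Now let $x\in I_{w'}$.  We have shown that $|S_{i,t}(x)|\le3m/\lambda$ for
  all $i\in\cI$ and $t<\tau$.  Let $b\in\cB$ and let $J$ be a set of
  consecutive integers~$n$ with $Q(w)\le b^n<Q(w')$.  Then $\#J\le2M$.  For
  $i\in\cI_b$, the sum $\sum_{n\in J}\psi_i(b^nx)$ is a difference of two of
  these values $S_{i,t}(x)$ plus at most $2L$ further terms.  Its modulus is
  therefore at most $7B^7m^3$, and Lemma~\ref{lem:reduction} gives
  \begin{equation}\label{eq:inB}
    \Delta_b(J,x)\le60B^8m^4.
  \end{equation}

  It remains to treat an arbitrary base $b\le r$, with $J$ as in the
  definition of a uniform extension.  Some power~$b^\ell$ belongs to~$\cB$.
  For $0\le j<\ell$, the integers~$n$ with $\ell n+j\in J$ are consecutive.
  After removing at most one of them, \eqref{eq:inB} applies to them in
  base~$b^\ell$.  The preimage in $[0,1)$ of an interval under
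  $y\mapsto\{b^jy\}$ is a union of $b^j$ intervals with the same total
  length.  Hence
  \begin{displaymath}
    \Delta_b(J,x)\le\sum_{j<\ell}\bigl(60\,b^jB^8m^4+1\bigr)\le61B^9m^4.
    \qedhere
  \end{displaymath}
\end{proof}

\section{Greedy extensions are computable in polynomial time}\label{sec:time}

The definition of the greedy extension does not mention the constant~$K$ of
Lemma~\ref{lem:decay}.  The algorithm below uses~$K$ only to skip
computations whose outcome is known in advance.  Thus the numbers of
Theorems~\ref{thm:1} and~\ref{thm:2} do not depend on any unspecified
constant.  The degree of the polynomial that bounds the running time does
depend on~$K$, and we have not estimated it.

\begin{proposition}\label{pro:time}
  The greedy extension of~$w$ of order~$m$ is computable from $u_0$, $u_1$,
  $w$ and~$m$.  For fixed $u_0,u_1$ and for $m\ge m_0$, it is computable in
  time polynomial in $M+\log Q(w)$.
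\end{proposition}
\begin{proof}
  We describe the computation for every~$m$ and bound its cost for
  $m\ge m_0$.  In that range the proof of Proposition~\ref{pro:uniform}
  shows that the hypothesis of Lemma~\ref{lem:step} always holds.

  There are at most $M$ rounds of steps (i) to~(iv), and each appends at
  most $L$ words.  Every function involved is a trigonometric polynomial
  with $M^{O(1)}$ terms.  Its frequencies, and the rational points at which
  it is evaluated, have $O(M+\log Q(w))$ bits.  Its coefficients are given
  by elementary functions of rational numbers.  So coefficients and values
  can be computed to within any fixed power of $1/M$ in polynomial time, by
  numerical routines that we fix once and for all.  This deals with
  step~(i).

  In step~(ii) the sign of~$\alpha_{i,t}$ is that of the rational
  number~$\sigma_{i,t}$.  The sums to be compared are either zero or at
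  least $M^{-O(1)}$.  Since $\#\cB<B$, it is enough to compute them with
  relative error $1/(3B)$ and to take the first base with the largest
  result.  The integer~$n$ is found by testing the condition of
  Lemma~\ref{lem:position}, in which only the exponents~$n'$ with
  $c^{n'}\le Hb^n+T$ matter.

  Steps (iii) and~(iv) require $\mu_v(f)$ to within $1/M$, where $f$ is
  $Y_{t-1}$ or~$W_t$.  From the computed coefficients of~$f$, take an
  integer $s\ge1$ with $2^s\ge40M\|f\|$.  By Lemma~\ref{lem:step} we can
  take $s=O(m)$.  For each frequency~$\xi$ in the expression of~$f$, apply
  \eqref{eq:split} repeatedly, stopping at the words~$v'$ with
  $Q(v')\ge2^s|\xi|$.  Replace each~$\mu_{v'}$ by the point mass at
  $g_{v'}(0)$.  This changes $\mu_v(e_\xi)$ by at most $2\pi\,2^{-s}$, so it
  yields a rational approximation of $\mu_v(e_\xi)$ with error at most
  $8\cdot2^{-s}$.  Replace the approximation by~$0$ if its modulus is at
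  most $9\cdot2^{-s}$.  The final error is at most $17\cdot2^{-s}$, which
  gives $\mu_v(f)$ with the required accuracy.

  If $|\xi|\ge2^{Ks}Q(v)$, Lemma~\ref{lem:decay} shows that this routine
  returns~$0$, so it need not be run.  Otherwise, by~\eqref{eq:cf}, it stops
  at depth at most $(K+1)s$ and visits $M^{O(1)}$ words.
\end{proof}

\end{document}
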